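\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\newenvironment{proof}{\par\noindent{\bf Proof: }}{\hfill$\Box$\par\medskip}
\newcommand{\noproof}{\hfill$\Box$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{definition}[theorem]{Definition}}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\K}{\mathbb K}\newcommand{\HH}{\mathcal H}

\begin{document}

\title{Acyclic Groups, Assembly, and the Realisation of Classifiable $C^\ast$-algebras as Crossed Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that every unital stably finite classifiable $C^\ast$-algebra is the crossed product of a free minimal action of an elementary amenable group on a finite-dimensional continuum. We control $K$-theory by means of the Davis-L\"uck description of the Baum-Connes assembly map with coefficients.

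Keywords: Crossed product, Minimal action, Elliott invariant, Assembly map

AMS 2020 Mathematics Subject Classification: 46L35, 46L55, 19K35, 37B05

\tableofcontents

\section{Introduction}

Let $G$ be a countable group acting on a compact metrisable space $X$. In many cases the crossed product $C(X)\rtimes G$ is {\em classifiable}, meaning that it is unital, simple, separable, nuclear and $\mathcal Z$-stable, and satisfies the universal coefficient theorem. Such algebras are determined by $K$-theory and traces. The following result is due to Kerr and Naryshkin \cite{KN}, building on \cite{Kerr}.

\begin{theorem}\label{KN}
Let a countably infinite elementary amenable group $G$ act freely and minimally on a finite-dimensional compact metrisable space $X$. Then $C(X)\rtimes G$ is classifiable and stably finite. \noproof
\end{theorem}

The converse problem asks which stably finite classifiable algebras are crossed products. For background on dynamical models, see \cite{DPS3} and the problem list \cite{STW}.

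The answer for $\Z$ acting on the Cantor set is classical \cite{GPS}. But no action of $\Z$ gives an algebra with $K_1=0$, such as an AF algebra or the Jiang-Su algebra $\mathcal Z$. Deeley, Putnam and Strung \cite{DPS1,DPS3} realised $\mathcal Z$, and large families of algebras that are projectionless or of real rank zero, by breaking the orbits of minimal homeomorphisms. The most general result we know is that of Li \cite{Li}: every stably finite classifiable algebra comes from a {\em twisted} principal \'etale groupoid. The twist is used to produce torsion in $K_0$. These constructions give groupoids rather than group actions. For recent groupoid models in the purely infinite case, see \cite{DPS4,PG}.

Our starting point is Mitchener's description \cite{Mit} of the Baum-Connes assembly map with coefficients. The crossed product $C^\ast$-categories of the orbits $G/H$ have $K$-theory spectra, and these spectra determine the assembly map in the manner of Davis and L\"uck \cite{DL}. For a torsion-free amenable group only the free orbit matters, so $\K(C(X)\rtimes G)$ is the homotopy orbit spectrum of $\K(C(X))$. We use this as a method of construction: we attach one orbit of generators at a time to the cohomology of $X$, until the homotopy orbits are the ones we want. The outcome is a complete solution of the problem.

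\begin{theorem}\label{intro}
Let $A$ be a stably finite classifiable $C^\ast$-algebra. Then $A\cong C(X)\rtimes G$ for a free minimal action of a countable, torsion-free, acyclic, elementary amenable group $G$ on a finite-dimensional continuum $X$. If $K_1(A)=0$, we can take $X$ to be one-dimensional. \noproof
\end{theorem}

In particular, the twist in Li's theorem is never needed for these algebras. The group $G$ depends on $A$, and we make no claim about any fixed group.

Most of the article is spent building the action. Section \ref{acyclic} realises the trace simplex, and section \ref{relations} realises $K_0(A)$ by rotation numbers on an infinite torus. The torus carries unwanted cohomology. Sections \ref{toral} and \ref{blow} give two operations which, applied alternately, remove it without changing the invariant measures.

Torsion-free amenable acyclic groups have recently been used to construct $C^\ast$-algebras by Curda, Hua and Slutsky \cite{CHS}, who obtain counterexamples to $C^\ast$-superrigidity. The case $A=\mathcal Z$ of our theorem needs little more than such groups and the spaces of \cite{DPS1}, and we claim no priority for it. The difficulty lies in allowing an arbitrary pairing with traces together with arbitrary torsion.

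\section{Preliminaries}

A {\em continuum} is a compact connected metrisable space. We write $H^\ast(X)$ for integral \v Cech cohomology. A space is {\em acyclic} if it has the cohomology of a point, and a group is {\em acyclic} if it has the integral homology of a point. We write $\Lambda^{(\Omega)}$ for a restricted direct power, and $e(\ell)=\exp(2\pi i\ell)$. The trivial group counts as cyclic.

\begin{definition}
A {\em system} $(G,X)$ is an action of a countable, torsion-free, acyclic, elementary amenable group on a continuum with more than one point. Its simplex of invariant probability measures is $M(G,X)$. A Borel set is {\em null} if it is null for all of these measures.

The system is {\em regular} if it is minimal and $X$ has a base of open sets with null boundary. It is {\em essentially free} if each $g\neq1$ has a null set of fixed points.
\end{definition}

By amenability, a system is minimal exactly when every invariant measure has full support. These measures then have no atoms. By compactness, the condition on boundaries holds as soon as, for any $x\neq y$, some open set with null boundary contains $x$ and misses a neighbourhood of $y$.

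We often use the following elementary fact. If a group acts on $B$ with a unique invariant probability measure $\mu$, and acts trivially on $W$, then the invariant probability measures on $B\times W$ are the products $\mu\otimes\kappa$.

\begin{definition}
An {\em extension} of $(G,X)$ is a system $(G',X')$ with $G\leq G'$, together with a $G$-map $X'\to X$. It is {\em tight} if the induced map $M(G',X')\to M(G,X)$ is bijective.
\end{definition}

\begin{proposition}\label{limit}
Let $(G_k,X_k)$ be a sequence of regular systems, each a tight extension of the last. Then $(G,X)=(\bigcup G_k,\varprojlim X_k)$ is a regular tight extension of each of them, and
$$H_p(G;H^q(X))=\varinjlim H_p(G_k;H^q(X_k)).$$
\end{proposition}

\begin{proof}
An invariant measure on $X$ is the same as a compatible sequence of invariant measures on the spaces $X_k$. This gives tightness and full support. Preimages of open sets with null boundary form a base. Finally, \v Cech cohomology and group homology are continuous.
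\end{proof}

For a bounded below cochain complex $\mathcal C$ of $G$-modules, write $\HH_n(\mathcal C)=H_n(\Z\otimes^L_{\Z G}\mathcal C)$, where cochains of degree $q$ have homological degree $-q$. These groups have long exact sequences and commute with direct limits. Filtering a free resolution of $\Z$ gives a convergent spectral sequence
\begin{equation}\label{ss}
E^2=H_p(G;H^q(\mathcal C))\ \Longrightarrow\ \HH_{p-q}(\mathcal C),
\end{equation}
in which $d^r$ lowers $p$ by $r$. When $\mathcal C$ is the Alexander-Spanier complex of a $G$-space $X$, we write $\HH_n(X)$.

For a $G$-$C^\ast$-algebra $A$, let $\mathbb E(G/H)=\K(A\rtimes_r\overline{G/H})$, where $\overline{G/H}$ is the transport groupoid. This functor extends to an excisive functor $\mathbb E^\%$ on $G$-$CW$-complexes, and $\mathbb E^\%(\underline EG)\to\mathbb E^\%(\mathrm{pt})$ is the Baum-Connes assembly map \cite{Mit}; see also the proofs in \cite{Kranz,BEL}. It is an equivalence for amenable groups \cite{HK}. Thus we have the following.

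\begin{theorem}\label{ass}
Let $G$ be countable, torsion-free and amenable. Then there is a stable equivalence
$$EG_+\wedge_G\K(A)\simeq\K(A\rtimes G),$$
natural in $A$ and for inclusions of groups. Here $\K(A)$ is modelled by $\mathbb E(G/1)$. \noproof
\end{theorem}

An invariant probability measure $\nu$ defines a tracial state $\tau_\nu$ on $C(X)\rtimes G$. For a free action, this identifies $M(G,X)$ with the tracial state space.

\begin{proposition}\label{rot}
Let a countable torsion-free amenable group $G$ act on $X$, where $X$ is an annulus or a continuum of dimension at most one. Suppose that $H_p(G;H^q(X))=0$ for $p\geq2$. Then there are natural exact sequences
$$0\to\Z[1]\to K_0(C(X)\rtimes G)\stackrel{\partial}{\to}H_1(G;H^1(X))\to0,$$
$$0\to H_0(G;H^1(X))\to K_1(C(X)\rtimes G)\to H_1(G;\Z)\to0.$$
Suppose that $s\in G\setminus\{1\}$, $f\in C(X,\T)$ and $\ell\in C(X,\R)$ satisfy $s\ell=\ell$ and $sf=e(\ell)f$. Then there is a class $b$ with $\partial b=[s]\otimes[f]$ and $\tau_\nu(b)=\int\ell\,d\nu$ for all $\nu$.
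\end{proposition}

\begin{proof}
We have $K^0(X)=\Z$ and $K^1(X)=H^1(X)$. The homotopy orbit spectral sequence for theorem \ref{ass} has only two columns, which gives the exact sequences.

For the last claim, the map $(f,\ell)$ and naturality reduce us to the group $\langle s\rangle$ acting by a twist on an annulus $\T\times I$. By the Pimsner-Voiculescu sequence and Exel's rotation number formula \cite{Exel}, the group $K_0$ is then generated by $[1]$ and a class $b$ with $\tau_\nu(b)\equiv\int\ell\,d\nu$ modulo $\Z$. The difference is continuous in $\nu$, so adding a multiple of $[1]$ makes it vanish. By exactness, $\partial b=\pm[s]\otimes[f]$. The sign is unchanged when we enlarge $I$, and we absorb it into the definition of $\partial$.
\end{proof}

Finally, we need the classification theorem \cite{GLN,EGLN,TWW,CETWW}, in the form stated in \cite{CGSTW}.

\begin{theorem}\label{class}
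A classifiable $C^\ast$-algebra $A$ is determined up to isomorphism by $K_0(A)$, the class $[1]$, the group $K_1(A)$, the trace simplex $T(A)$, and the pairing $\rho\colon K_0(A)\to\operatorname{Aff}T(A)$. \noproof
\end{theorem}

\section{Acyclic Actions}\label{acyclic}

By \cite{DPS1}, there is an infinite acyclic continuum $B_0$ with a minimal uniquely ergodic homeomorphism. We make the acting group acyclic by Mather's device \cite{Mather}.

\begin{proposition}\label{B}
Every countable torsion-free elementary amenable group embeds in an acyclic group of the same kind. Further, there is a minimal, essentially free system $(\Lambda,B)$ such that $B$ is acyclic, there is just one invariant probability measure $\mu$, and some $\lambda_0\in\Lambda$ has no fixed points.
\end{proposition}

\begin{proof}
Given a group $K$, consider the sequences $\Z\to K$ that are trivial far to the left and constant far to the right. Let $K^+$ be their semidirect product with the shift, and embed $K$ at coordinate $0$. The group $K^+$ is countable, torsion-free and elementary amenable if $K$ is.

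Let $\phi(k)$ equal $k$ at positive coordinates and $1$ elsewhere. Then $\phi(K)$ commutes with $K$, and a shift conjugates $\phi(k)$ to $k\phi(k)$ for all $k$. So the union of $K\leq K^+\leq K^{++}\leq\cdots$ is binate, and hence acyclic \cite{Ber}.

If $K$ acts on $W$, then $K^+$ acts on $W^\Z$, and projection to coordinate $0$ is $K$-equivariant. Suppose that $W$ has a unique invariant measure, which is atomless and of full support, and that the action is essentially free. Invariance under $K^{(\Z)}$ forces an invariant measure on $W^\Z$ to be the product measure. A fixed point of an element involving a non-zero shift has one coordinate determined by another, so the action of $K^+$ is again essentially free.

Start with $\Z$ acting on $B_0$, and pass to the limit. The resulting space $B$ is a countable power of $B_0$, so it is acyclic. Let $\lambda_0$ generate the original copy of $\Z$.
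\end{proof}

We fix $\Lambda$, $B$, $\mu$ and $\lambda_0$ for the rest of the article.

\begin{lemma}\label{slow}
There are continuous functions $\theta_i\colon B\to[0,1]$ such that $\|\theta_i\circ\lambda-\theta_i\|_\infty\to0$ for each $\lambda\in\Lambda$, and the distribution of $(y,\theta_i(y))$ under $\mu$ tends to $\mu\otimes\mathrm{Leb}$.
\end{lemma}

\begin{proof}
By the theorems of Dye and Ornstein-Weiss \cite{OW}, the orbit relation is measurably isomorphic to the tail relation on $\{0,1\}^{\mathbb N}$ with its uniform measure. Reading a remote tail as a binary expansion gives uniformly distributed measurable functions $\vartheta$ that are asymptotically invariant in $L^1$.

Let $(\Phi_i)$ be a right F\o lner sequence. Choose $\vartheta$ with $\|\vartheta\circ\phi-\vartheta\|_1<1/i$ for $\phi\in\Phi_i$, and a continuous $\theta\colon B\to[0,1]$ with $\|\theta-\vartheta\|_1<1/i$. Put $\theta_i=|\Phi_i|^{-1}\sum_{\phi\in\Phi_i}\theta\circ\phi$. The first claim holds, and $\|\theta_i-\vartheta\|_1<2/i$. Any limit of the joint distributions is therefore invariant on $B\times[0,1]$, with second marginal $\mathrm{Leb}$. It is thus the product.
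\end{proof}

The next argument is that of Glasner and Weiss \cite{GW}, adapted to the group $\Lambda$.

\begin{proposition}\label{cocycle}
Let $P$ be a countable free abelian group, with dual torus $\widehat P$. Then there is a uniquely ergodic action of $\Lambda$ on $B\times\widehat P$ of the form $\lambda(y,z)=(\lambda y,c_\lambda(y)z)$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the closure in $\prod_\Lambda C(B,\widehat P)$ of the coboundaries $c_\lambda=(h\circ\lambda)/h$. Fix $f\in C(B)$, a non-trivial character $\chi$ of $\widehat P$, and $\varepsilon>0$. The cocycles in $\mathcal B$ all of whose invariant measures $m$ satisfy $|\int f\otimes\chi\,dm|<\varepsilon$ form an open set.

This set is dense. Indeed, choose a path $v$ in $\widehat P$ with $\chi(v(r))=e(r)$. The coboundaries of $h\cdot(v\circ\theta_i)$ tend to that of $h$. Each defines an action conjugate to the one with trivial cocycle, so its invariant measures satisfy
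$$\Big|\int f\otimes\chi\,dm\Big|\leq\Big|\int f\,\chi(h)\,e(\theta_i)\,d\mu\Big|.$$
The right side tends to $0$ by lemma \ref{slow}.

By Baire's theorem, there is a cocycle for which all these integrals vanish. Its only invariant measure is $\mu\otimes\mathrm{Haar}$.
\end{proof}

Downarowicz \cite{Dow} realised every metrisable Choquet simplex by a Cantor minimal system. We need a realisation on an acyclic space, and obtain it by an approximate intertwining.

\begin{theorem}\label{simplex}
For each non-empty metrisable Choquet simplex $\Delta$, there is a regular system $(\Lambda,Y)$ with $Y$ acyclic and $M(\Lambda,Y)\cong\Delta$.
\end{theorem}

\begin{proof}
By \cite{LL}, $\Delta$ is the inverse limit of finite-dimensional simplices $\Delta_n$ under affine maps $a_n\colon\Delta_{n+1}\to\Delta_n$. These maps do not increase the $\ell^1$-distance in barycentric coordinates.

Let $\Lambda$ act on $B\times\Delta_n^\Lambda$ by $\lambda(y,\gamma)=(\lambda y,\gamma(\,\cdot\,\lambda))$. For $F\subseteq\Lambda$ finite and $\delta>0$, put
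$$Y_n(F,\delta)=\{(y,\gamma)\ |\ \|\gamma(\phi\lambda)-\gamma(\lambda)\|\leq\delta\ \textrm{ for }\phi\in F,\ \lambda\in\Lambda\}.$$
This invariant set is the product of $B$ and a compact convex set, so it is acyclic. As $F$ grows and $\delta\to0$, it decreases to the set $\Sigma_n=B\times\Delta_n$ where $\gamma$ is constant.

For a probability measure $m$, put $\beta(m)=\int\gamma(1)\,dm\in\Delta_n$. For $p\in\Delta_n$ with barycentric coordinates $p_v$, let $\mu_p=\mu\otimes\sum_vp_v\delta_v$, an invariant measure on $\Sigma_n$.

We choose spaces $Y_n=Y_n(F_n,\delta_n)$, with metrics of diameter at most one, and equivariant $1$-Lipschitz maps $\pi_n\colon Y_{n+1}\to Y_n$. Measures are given the Wasserstein metric $d$. We require that, for all $m\in M(\Lambda,Y_{n+1})$:
\begin{itemize}
\item[(a)] $d(\pi_{n\ast}m,\mu_{a_n\beta(m)})<\varepsilon_n$;
\item[(b)] $\pi_{n\ast}m$ gives positive mass to every ball of radius $2^{-n}$ centred in $\Sigma_n$;
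\item[(c)] $\pi_n(Y_{n+1})$ lies within $2^{-n}$ of $\pi_n(\Sigma_{n+1})$.
\end{itemize}
To specify $\varepsilon_n$, choose a finite family $\mathcal D_n$ of disjoint closed subsets of $Y_n$, of diameter below $2^{-n}$, whose interiors have total $\mu_v$-measure above $1-2^{-n}$ for each vertex $v$. Take $\varepsilon_n<2^{-n}$ so small that (a) implies
\begin{equation}\label{close}
\|\beta(\pi_{n\ast}m)-a_n\beta(m)\|<2^{-n},\qquad\pi_{n\ast}m\Big(\bigcup\mathcal D_n\Big)>1-2^{-n}.
\end{equation}

Suppose that $Y_n$ is given. For $p\in\Delta_{n+1}$, take the step function on $\R/\Z$ whose values are the vertices of $\Delta_n$, on consecutive intervals with lengths the coordinates of $a_np$. Replace it by its moving average over a short window, and insert a space-filling curve on a short interval. We obtain a continuous map $w\colon[0,1]\times\Delta_{n+1}\to\Delta_n$ with the following property. For every probability measure $\kappa$ on $\Delta_{n+1}$, with barycentre $\bar\kappa$, the measure $\mu\otimes w_\ast(\mathrm{Leb}\otimes\kappa)$ has support $\Sigma_n$ and lies within $\varepsilon_n/2$ of $\mu_{a_n\bar\kappa}$. Define
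$$\pi_n(y,\gamma)=\big(y,\ \lambda\mapsto w(\theta_i(\lambda y),\gamma(\lambda))\big).$$
This maps $Y_{n+1}(F,\delta)$ into $Y_n$ once $i$ and $F$ are large and $\delta$ is small.

As $i\to\infty$, we have $\pi_{n\ast}(\mu\otimes\kappa)\to\mu\otimes w_\ast(\mathrm{Leb}\otimes\kappa)$ uniformly in $\kappa$. Indeed, if $\kappa_i\to\kappa$, then any limit of the corresponding measures is an invariant measure on $\Sigma_n$ with second marginal $w_\ast(\mathrm{Leb}\otimes\kappa)$.

Condition (a) is open, and (b) follows from the open condition that finitely many smaller balls have positive mass. So we can fix $i$ such that these open conditions hold for all the invariant measures $\mu\otimes\kappa$ on $\Sigma_{n+1}$. By compactness they hold, together with (c), on $Y_{n+1}(F,\delta)$ for large $F$ and small $\delta$. This defines $Y_{n+1}$, and we then choose its metric.

The space $Y=\varprojlim Y_n$ is an acyclic continuum. For $m\in M(\Lambda,Y)$ with images $m_n$, put
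$$\Theta(m)_k=\lim_na_k\cdots a_{n-1}\beta(m_n).$$
By (\ref{close}), this defines a continuous affine map $\Theta$ into $\Delta$, with $\|\Theta(m)_n-\beta(m_n)\|\leq2^{1-n}$. By (a), $d(m_n,\mu_{\Theta(m)_n})\to0$, so $\Theta$ is injective. Given $q\in\Delta$, the image of $\mu_{q_n}$ in $Y_k$ has $\beta$-value within $2^{1-k}$ of $q_k$. A diagonal limit of these images is a measure $m$ with $\Theta(m)=q$.

Let $(y_n)\in Y$. By (b) and (c), the ball of radius $2^{1-n}$ about $y_n$ has positive $m_n$-measure. So every $m$ has full support.

The preimages of $\mathcal D_n$ in $Y$ have mesh tending to $0$. By (\ref{close}), any two disjoint closed subsets of $Y$ therefore have disjoint closed neighbourhoods whose union has measure arbitrarily near $1$, uniformly in $m$. Iterating, they have disjoint open neighbourhoods whose union has null complement. Hence $Y$ is regular.
\end{proof}

\section{Toral Extensions}\label{toral}

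\begin{definition}
Let $(G,X)$ be a system, and let $0\to C(X,\T)\to U\to P\to0$ be an exact sequence of $G$-modules, with $P$ countable and free abelian. The associated {\em toral extension} is the $G$-space $X_U$ of pairs $(x,\chi)$, where $\chi\colon U\to\T$ is a homomorphism extending evaluation at $x\in X$.
\end{definition}

Lifting a basis of $P$ identifies $X_U$ with $X\times\widehat P$. The group $G$ acts affinely on the fibres, and elements of $U$ are circle-valued functions on $X_U$. The K\"unneth formula gives $H^1(X_U)/H^1(X)=P$. If $H^q(X)=0$ for $q\geq2$, it gives exact sequences of $G$-modules
\begin{equation}\label{kun}
0\to H^1(X)\otimes{\textstyle\bigwedge^{q-1}}P\to H^q(X_U)\to{\textstyle\bigwedge^q}P\to0.
\end{equation}

We write $U$ additively. Given a subgroup $H\leq G$ and a cocycle $\kappa\colon H\to U$, we can {\em adjoin a generator} $z$ {\em over} $H$, subject to the relations $(h-1)z=\kappa(h)$ for $h\in H$. The resulting $G$-module contains $U$, with quotient $\Z[G/H]$. It is obtained by inducing the extension of $H$-modules defined by $\kappa$, and pushing out along $\mathrm{Ind}_H^GU\to U$.

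\begin{definition}
A system $(G,X)$ is {\em tame} if $H_p(G;H^q(X))=0$ for all $p\geq2$ and all $q$, and the groups $H^1(X)$, $H_0(G;H^1(X))$ and $H_1(G;H^2(X))$ are free abelian.
\end{definition}

Call a $G$-module $N$ {\em thin} if $H_p(G;N)=0$ for $p\geq2$ and $H_1(G;N)$ is free abelian. By Shapiro's lemma, a module induced from a $\Z$-free module over a cyclic subgroup is thin. By the long exact sequence, a module with an ascending filtration whose quotients are thin is thin. Recall also that a torsion-free virtually cyclic group is cyclic.

\begin{lemma}\label{kill}
Let $(G,X)$ be tame, with $\dim X\leq1$. Then it has a tame toral extension $X_U$ such that the map $H_p(G;H^1(X))\to H_p(G;H^1(X_U))$ is zero for $p=0$ and bijective for $p=1$.
\end{lemma}

\begin{proof}
Choose functions $f_i\in C(X,\T)$ representing a basis of $H_0(G;H^1(X))$, and an element $t\neq1$ of $G$. Adjoin generators $z_i$ over $\langle t\rangle$ with $(t-1)z_i=f_i$. Then $P=\bigoplus_i\Z[G/\langle t\rangle]$, and the boundary map $H_1(G;P)\to H_0(G;H^1(X))$ is bijective. The long exact sequence gives all the claims about $H^1(X_U)$, since $H_0(G;P)$ is free.

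For $q\geq1$, the module $\bigwedge^qP$ is a sum of modules induced from stabilisers of non-empty finite sets of cosets. These stabilisers are cyclic. By (\ref{kun}), $H^q(X_U)$ is thin for $q\geq2$.
\end{proof}

A toral extension is seldom minimal. We repair this by enlarging the group.

\begin{proposition}\label{minimal}
Let $X_U$ be a toral extension of a regular system $(G,X)$. Then $(G,X_U)$ has a regular, essentially free extension $(G',X')$ which is tight over $(G,X)$ and on which $G$ acts freely. It induces isomorphisms
$$H^q(X_U)\cong H^q(X'),\qquad H_p(G;H^q(X_U))\cong H_p(G';H^q(X')).$$
\end{proposition}

\begin{proof}
Put $\Omega=G\sqcup\coprod_{g\neq1}G/\langle g\rangle$ and $X'=X_U\times B^\Omega$. Let $G$ permute the coordinates of $B^G$. On $B^{G/\langle g\rangle}$, use the action coinduced from the action of $\langle g\rangle$ on $B$ in which $g$ acts as $\lambda_0$. Then $g$ acts on one coordinate as $\lambda_0$, so it has no fixed points.

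For $\omega\in\Omega$, let a copy $\Lambda_\omega$ of $\Lambda$ act on the coordinate $y_\omega$. When $\omega=g$ lies in the first summand $G$, let $\lambda\in\Lambda_g$ also translate the fibre $\widehat P$ by $g\cdot c_\lambda(y_g)$, where $c$ comes from proposition \ref{cocycle}. These actions commute, and are permuted by $G$. So $G'=\Lambda^{(\Omega)}\rtimes G$ acts on $X'$.

Each $\Lambda_\omega$ acts uniquely ergodically on the coordinates it moves. Thus the invariant measures are exactly $\nu\otimes\mathrm{Haar}\otimes\mu^\Omega$, with $\nu\in M(G,X)$. Tightness and regularity follow. Essential freeness is checked as in proposition \ref{B}, using the coordinates $B^G$ for elements outside $\Lambda^{(\Omega)}$.

Since $B^\Omega$ is acyclic, the projection to $X_U$ is an isomorphism on cohomology. The maps $c_\lambda$ are null-homotopic because $H^1(B)=0$. So the acyclic group $\Lambda^{(\Omega)}$ acts trivially on cohomology. The Hochschild-Serre spectral sequence gives the last claim, which for $q=0$ shows that $G'$ is acyclic.
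\end{proof}

\section{Blowing Up}\label{blow}

Our second operation changes a system only over a null set. Constructions of this kind go back to Floyd \cite{Floyd}, and are used to prescribe $K$-theory in \cite{DPS2}.

\begin{definition}
Let $(G,X)$ be a regular, essentially free system. Let $C\subseteq X$ be a closed null set, $F$ a path-connected continuum, and $\psi\colon X\setminus C\to F$ a continuous map. The {\em blow-up} is the space
$$X_\psi=\{(x,\xi)\in X\times F^G\ |\ \xi_g=\psi(gx)\textrm{ whenever }gx\notin C\},$$
with action $h(x,\xi)=(hx,(\xi_{gh})_g)$ and projection $\pi\colon X_\psi\to X$.
\end{definition}

The fibres of $\pi$ are powers of $F$, so $X_\psi$ is a continuum. They are single points outside the null set $GC$, so the extension is tight and essentially free.

\begin{lemma}\label{regular}
Suppose that either $F=\T$ or $\psi$ is constant. Let $K\subseteq X\setminus C$ be compact. Then $\psi$ can be altered outside $K$ so that $(G,X_\psi)$ is regular.
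\end{lemma}

\begin{proof}
For a non-empty finite set $J\subseteq G$, put $C_J=\bigcap_{g\in J}g^{-1}C$. List triples $(J_n,x_n,\xi^n)$ so that, for each $J$, the pairs $(x_n,\xi^n)$ with $J_n=J$ run through a dense subset of $C_J\times F^J$, each occurring infinitely often.

Choose $x_n'\notin GC$ within $1/n$ of $x_n$, with trivial stabiliser, so that the points $gx_n'$ for $g\in J_n$ lie outside $K$ and within $1/n$ of $C$. Choose the $x_n'$ in distinct orbits. This is possible because null sets have dense complement.

The points $gx_n'$, with $g\in J_n$, form a closed discrete subset of $X\setminus C$. Surround them by a locally finite family of disjoint closed balls in $X\setminus C$, missing $K$. Alter $\psi$ inside these balls so that $\psi(gx_n')=\xi^n_g$. If $F=\T$, multiply by the exponential of a bump function. If $\psi$ is constant, compose a bump function with a path.

We claim that the points over $X\setminus GC$ are now dense. Take $(x,\xi)\in X_\psi$ and a finite set of coordinates, and let $J$ consist of those coordinates $g$ with $gx\in C$. By construction, $x$ is a limit of points $x'\notin GC$ with $\psi(gx')\to\xi_g$ for $g\in J$. For the other coordinates the same holds by continuity.

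A neighbourhood of a one-point fibre contains the preimage of an open set. So every invariant measure has full support.

It remains to separate points. Preimages of sets in $X$ deal with different fibres. By translation, we may then assume that two points differ in the coordinate $\xi_1$. Let $F_0$ and $F_1$ be disjoint closed neighbourhoods of the two values. Cover $\psi^{-1}(F_0)$ by a family of open sets with null boundary, locally finite in $X\setminus C$, whose closures miss $C\cup\psi^{-1}(F_1)$. Their union $V$ has null boundary. The open set
$$\pi^{-1}(V)\cup\{\xi_1\in\operatorname{int}F_0\}$$
contains the first point and misses $\{\xi_1\in F_1\}$. It agrees with $\pi^{-1}(V)$ outside $\pi^{-1}(C)$, so its boundary is null.
\end{proof}

\begin{lemma}\label{leray}
Let $F=\T$. Then $\HH_n(X)\to\HH_n(X_\psi)$ is bijective for $n\geq0$. The maps $\HH_{-1}(X)\to\HH_{-1}(X_\psi)$ and $H^1(X)\to H^1(X_\psi)$ are injective, with free abelian cokernels.
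\end{lemma}

\begin{proof}
We have $\pi_\ast\Z=\Z$. For $q\geq1$, cup products of the coordinates $\xi_g$ define a map of sheaves
$$\bigoplus_{|J|=q}\Z_{C_J}\longrightarrow R^q\pi_\ast\Z.$$
It is an isomorphism on stalks, since the fibre over $x$ is the torus with coordinates $\{\xi_g\ |\ gx\in C\}$.

Let $\mathcal Q$ be the cone of the map from the cochains of $X$ to those of $X_\psi$. The truncations of $R\pi_\ast\Z$ give an exhaustive equivariant filtration of $\mathcal Q$. Its $q$-th quotient, for $q\geq1$, has $n$-th cohomology $\bigoplus_{|J|=q}H^{n-q}(C_J)$.

A torsion-free group permutes its non-empty finite subsets freely. So these modules are induced from the trivial subgroup. By (\ref{ss}), the $q$-th quotient has $\HH_n=0$ for $n>-q$. Therefore $\HH_n(\mathcal Q)=0$ for $n\geq0$, while $\HH_{-1}(\mathcal Q)=H^0(C)$. Also, $H^0(\mathcal Q)=0$ and $H^1(\mathcal Q)=\bigoplus_GH^0(C)$. Since $H^0(C)$ is free abelian, the long exact sequences give the result.
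\end{proof}

\begin{theorem}\label{reduce}
Let $X_U$ be a tame toral extension of a regular system $(G,X)$. Then $(G,X_U)$ has a regular tame extension $(G',X')$, tight over $(G,X)$, such that $\dim X'\leq1$, the group $G$ acts freely on $X'$, and
$$H_1(G;H^1(X_U))\to H_1(G';H^1(X'))$$
is bijective.
\end{theorem}

\begin{proof}
Let $(G',W_0)$ be given by proposition \ref{minimal}. It is tame. We form a sequence of regular blow-ups $W_0\leftarrow W_1\leftarrow\cdots$, all with group $G'$.

Given a closed set $K\subseteq W_i$ and a map $\psi_0\colon K\to\T$, extend $\psi_0$ to an open neighbourhood $V$ with null boundary $C$, and by $1$ outside $\overline V$. Apply lemma \ref{regular} to obtain $W_{i+1}$. The coordinate $\xi_1$ extends $\psi_0\circ\pi$ to all of $W_{i+1}$.

For each $i$, let $K$ run through the finite unions of closures of members of a countable base of $W_i$. Let $\psi_0$ run through a countable dense subset of $C(K,\T)$. Arrange that the pull-back of each such pair is treated at some stage, and put $X'=\varprojlim W_i$. This is regular and tight by proposition \ref{limit}.

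Any map from a closed subset of $X'$ to $\T$ is uniformly close to, and so homotopic to, the restriction of one of these pull-backs. By homotopy extension, it extends to $X'$. Alexandroff's characterisation of dimension \cite{Eng} gives $\dim X'\leq1$.

By tameness and (\ref{ss}), we have $\HH_n(W_0)=0$ for $n\geq1$, the group $\HH_{-1}(W_0)$ is free, and
$$0\to\Z\to\HH_0(W_0)\to H_1(G';H^1(W_0))\to0$$
is exact. By lemma \ref{leray}, $\HH_n(X')=\HH_n(W_0)$ for $n\geq0$. The groups $\HH_{-1}(X')$ and $N=H^1(X')$ are free, being ascending unions with free quotients.

For $X'$, the spectral sequence has two rows, and $G'$ is acyclic. So $H_{n+1}(G';N)=\HH_n(X')$ for $n\geq2$ and for $n=-1$, and we have an exact sequence
$$0\to\HH_1(X')\to H_2(G';N)\to\Z\to\HH_0(X')\to H_1(G';N)\to0.$$
The map from $\Z$ is injective, as it is for $W_0$. All the remaining claims follow.
\end{proof}

\section{Generators and Relations}\label{relations}

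We realise a generator of $K_0$ by adjoining a circle over a cyclic group, and a relation by adjoining circles over copies of $\Z^2$. Products of two circles must not contribute to $\HH_0$. For this reason the copies of $\Z^2$ need small intersections.

\begin{lemma}\label{group}
Let $(S_r)$ be a countable family of infinite cyclic subgroups of $\Q$. Then there is a countable, torsion-free, acyclic, elementary amenable group $G\geq\Q$, with a surjection $G\to\Lambda$ that is trivial on $\Q$, and with subgroups $H_r=S_r\times\langle t_r\rangle\cong\Z^2$, such that $H_r\cap g^{-1}H_{r'}g$ is cyclic unless $r=r'$ and $g\in H_r$.
\end{lemma}

\begin{proof}
Embed $\Q\times\langle t\rangle\cong\Q\times\Z$ in an acyclic group $D$, as in proposition \ref{B}, and put $\bar G=\Lambda\times D$. Let $\Omega=\coprod_r\bar G/S_r$, with base points $\omega_r$, and let $G=\Lambda^{(\Omega)}\rtimes\bar G$. Put $t_r=b_rt$, where $b_r$ equals $\lambda_0$ at $\omega_r$ and $1$ elsewhere. Then $H_r$ maps isomorphically onto $\bar H_r=S_r\times\langle t\rangle$. The $\Lambda^{(\Omega)}$-components of its elements are supported in $\bar H_r\omega_r$.

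Consider an element $bh\in G$ and an infinite orbit of $\langle h\rangle$ in $\Omega$. The ordered product
$$\cdots b(h\omega)\,b(\omega)\,b(h^{-1}\omega)\cdots$$
is unchanged when $bh$ is conjugated by an element of $\Lambda^{(\Omega)}$, because the new terms telescope. For $t_r^k$, with $k>0$, its value on the orbit of $\omega_r$ is $\lambda_0$.

Suppose that $L=H_r\cap g^{-1}H_{r'}g$ has rank two, and let $\bar g$ be the image of $g$ in $\bar G$. Then $gt_r^kg^{-1}\in H_{r'}$ for some $k>0$. This element has a non-trivial product on the orbit of $\bar g\omega_r$, so $\bar g\omega_r\in\bar H_{r'}\omega_{r'}$. Hence $r=r'$ and $\bar g\in\bar H_r$.

After multiplying $g$ on the left by an element of $H_r$, we have $g\in\Lambda^{(\Omega)}$. Then $g$ centralises $L$, so its finite support is $L$-invariant. But the orbits of $L$ in $\Omega$ are infinite, since stabilisers in $\bar G$ are cyclic. Thus $g=1$.
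\end{proof}

\begin{theorem}\label{seed}
Let $E$ be an abelian group generated by $u,x_1,x_2,\ldots$, let $\Delta$ be a non-empty metrisable Choquet simplex, and let $\rho\colon E\to\operatorname{Aff}\Delta$ be a homomorphism with $\rho(u)=1$. Then there is a regular system $(G,Y)$ with $M(G,Y)=\Delta$, a tame toral extension $Y_U$, and elements $s_n\in G\setminus\{1\}$, $\ell_n\in C(Y,\R)$ and $f_n\in C(Y_U,\T)$ such that:
\begin{itemize}
\item $s_n\ell_n=\ell_n$, $s_nf_n=e(\ell_n)f_n$, and $\int\ell_n\,d\nu=\rho(x_n)(\nu)$ for $\nu\in\Delta$;
\item $x_n\mapsto[s_n]\otimes[f_n]$ defines an isomorphism $E/\Z u\cong H_1(G;H^1(Y_U))$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $(\Lambda,Y)$ from theorem \ref{simplex}. The integration map $C(Y,\R)\to\operatorname{Aff}\Delta$ is onto. Indeed, its range is dense, and it is isometric modulo the closed span of the coboundaries, by the Hahn-Banach theorem and Jordan decomposition. Choose a linear section fixing the constant $1$, and let $\ell_n$ be the image of $\rho(x_n)$.

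Let $I$ be the set of $n$ for which $x_n$ has finite order, $m_n$, modulo $\langle u,x_1,\ldots,x_{n-1}\rangle$. Then $E$ is presented by relations
$$m_nx_n=k_{n0}u+\sum_{0<i<n}k_{ni}x_i\qquad(n\in I).$$
Put $m_n=1$ for $n\notin I$, and $s_n=(m_1\cdots m_n)^{-1}\in\Q$ for $n\geq0$. We write $\Q$ multiplicatively from now on, so that $s_n^{m_n}=s_{n-1}$.

Apply lemma \ref{group} to the groups $S_{n,j}=\langle s_{n-1}\rangle$, where $n\in I$ and $j\geq1$. Let $G$ act on $Y$ through $\Lambda$. The subgroup $\Q$ acts trivially.

Starting from $C(Y,\T)$, adjoin $f_n$ over $\langle s_n\rangle$ with $(s_n-1)f_n=e(\ell_n)$. For $0<i<n$, write $s_i=s_{n-1}^d$ and $N_{ni}=1+s_{n-1}+\cdots+s_{n-1}^{d-1}\in\Z G$. For $n\in I$, put
$$z_{n,0}=f_n-\sum_{0<i<n}k_{ni}N_{ni}f_i.$$
Then $(s_{n-1}-1)z_{n,0}=e(m_n\ell_n-\sum k_{ni}\ell_i)=e(k_{n0})$, which is the neutral element. We can therefore successively adjoin $z_{n,j}$ over $H_{n,j}$, for $j\geq1$, with
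$$(s_{n-1}-1)z_{n,j}=0,\qquad(t_{n,j}-1)z_{n,j}=z_{n,j-1}.$$
Let $U$ be the resulting module, and $P=U/C(Y,\T)$. Since $Y$ is acyclic, $H^q(Y_U)=\bigwedge^qP$.

The module $P$ has an ascending filtration with quotients $\Z[G/\langle s_n\rangle]$ and $\Z[G/H_{n,j}]$. By lemma \ref{group}, any two distinct points in the disjoint union of these orbits have a cyclic common stabiliser. So finite sets of at least two points have cyclic stabilisers. The induced filtration shows that $\bigwedge^qP$ is thin for $q\geq2$.

It remains to compute $H_\ast(G;P)$. Fix $n\in I$ and put $S=\langle s_{n-1}\rangle$. Let $R_0=\Z[G/S]$, with generator called $z_{n,0}$. Let $R_j$ be obtained from $R_{j-1}$ by adjoining $z_{n,j}$ with the above relations. We have a map of exact sequences
$$\begin{array}{ccccccccc}
0&\to&\Z[G/S]&\xrightarrow{t_{n,j}-1}&\Z[G/S]&\to&\Z[G/H_{n,j}]&\to&0\\
&&\downarrow&&\downarrow&&\|\\
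0&\to&R_{j-1}&\longrightarrow&R_j&\to&\Z[G/H_{n,j}]&\to&0
\end{array}$$
where the vertical maps send the generator to $z_{n,j-1}$ and $z_{n,j}$. By induction and the five lemma, they are isomorphisms on $H_\ast(G;-)$. The map $t_{n,j}-1$ is zero on homology, since $t_{n,j}$ centralises $S$. Hence $R^{(n)}=\bigcup_jR_j$ has no homology in any degree.

By construction, there is an exact sequence
$$0\to\bigoplus_{n\in I}\Z[G/\langle s_{n-1}\rangle]\to\bigoplus_{n\geq1}\Z[G/\langle s_n\rangle]\oplus\bigoplus_{n\in I}R^{(n)}\to P\to0.$$
On $H_1$, the first map sends the $n$-th generator to
$$m_n[s_n]\otimes f_n-\sum_{0<i<n}k_{ni}[s_i]\otimes f_i.$$
It is thus injective, with cokernel $E/\Z u$. On $H_0$, it sends the $n$-th generator to $f_n$ plus a combination of earlier $f_i$. It is thus injective, with free cokernel. So $H_p(G;P)=0$ for $p\geq2$, we have $H_1(G;P)=E/\Z u$, and $H_0(G;P)$ is free.
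\end{proof}

\section{Assembly}

Let $A$ be a stably finite classifiable $C^\ast$-algebra. Put $E=K_0(A)$, $u=[1]$ and $\Delta=T(A)$, and let $\rho$ be the pairing. The group $E$ is countable, and $\Delta$ is a non-empty metrisable Choquet simplex.

\begin{lemma}\label{K0}
There is a free regular system $(G,X)$ with $\dim X=1$ and $M(G,X)=\Delta$, such that $K_1(C(X)\rtimes G)=0$ and there is an isomorphism $E\cong K_0(C(X)\rtimes G)$ respecting the unit and the pairing.
\end{lemma}

\begin{proof}
Apply theorem \ref{reduce} to the toral extension of theorem \ref{seed}, obtaining $(G_1,X_1)$. Given $(G_k,X_k)$, apply lemma \ref{kill} and then theorem \ref{reduce}, obtaining $(G_{k+1},X_{k+1})$.

By proposition \ref{limit}, the limit $(G,X)$ is regular, with simplex $\Delta$. It is one-dimensional, and it is free because $G_k$ acts freely on $X_{k+1}$. Each step is zero on $H_0(G_k;H^1(X_k))$ and bijective on $H_1(G_k;H^1(X_k))$. Hence $H_p(G;H^1(X))$ is $E/\Z u$ for $p=1$, and zero otherwise.

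Proposition \ref{rot} now shows that $K_1=0$, and gives an exact sequence
$$0\to\Z[1]\to K_0(C(X)\rtimes G)\stackrel{\partial}{\to}E/\Z u\to0.$$
Applied to $s_n$ and the pull-backs of $f_n$ and $\ell_n$, it also gives classes $b_n$ with $\partial b_n=x_n+\Z u$ and $\tau_\nu(b_n)=\rho(x_n)(\nu)$.

Suppose that $k_0u+\sum k_ix_i=0$ in $E$. Then $k_0[1]+\sum k_ib_i$ lies in $\ker\partial=\Z[1]$ and has trace zero, so it vanishes. Thus $u\mapsto[1]$ and $x_n\mapsto b_n$ define a homomorphism respecting the pairing. It is bijective by the five lemma.
\end{proof}

\begin{lemma}\label{K1}
Let $(G,X)$ be a free regular system with $X$ finite-dimensional, and let $L$ be a countable abelian group. Then there is a finite-dimensional regular tight extension $(G,X')$ which induces an isomorphism on $K_0$ of the crossed products, and satisfies
$$K_1(C(X')\rtimes G)\cong K_1(C(X)\rtimes G)\oplus L.$$
\end{lemma}

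\begin{proof}
Write $L$ as the cokernel of an injection of countable free abelian groups. Each of these groups is $H^1$ of the one-point compactification of a disjoint union of lines. The injection is induced by a map which sends suitable disjoint open intervals homeomorphically onto lines, and everything else to infinity. The suspension of its mapping cone is a path-connected continuum $F$, of dimension at most three, with $\widetilde K^0(F)=0$ and $K^1(F)=L$.

Let $X'$ be a regular blow-up with fibre $F$ and $C=\{x_0\}$, obtained from a constant map by lemma \ref{regular}. It is the union of a subspace homeomorphic to $X\setminus Gx_0$ and countably many copies of $F$. It is thus finite-dimensional, by the sum and addition theorems \cite{Eng}.

The projection $\pi$ and the coordinate $\xi_1\colon X'\to F$ give a map of spectra with $G$-action
$$\K(C(X))\vee\big(G_+\wedge\K(C_0(F\setminus\mathrm{pt}))\big)\longrightarrow\K(C(X')).$$
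We claim that it is a stable equivalence.

For finite $J\subseteq G$, let $X_J$ be the image of $X'$ in $X\times F^J$. The map $X_J\to X$ is a homeomorphism except over the points $g^{-1}x_0$ with $g\in J$, where the fibre is $F$. By excision, the cofibre of $\K(C(X))\to\K(C(X_J))$ has homotopy $\bigoplus_J\widetilde K^\ast(F)$. The coordinate $\xi_g$ is the identity on the fibre over $g^{-1}x_0$, and is constant on the other fibres. So these coordinates split the cofibre sequence. Passing to the limit over $J$ proves the claim.

Now take homotopy orbits and apply theorem \ref{ass}.
\end{proof}

Theorem \ref{intro} follows from these two lemmas.

\begin{theorem}\label{main}
Every stably finite classifiable $C^\ast$-algebra $A$ is isomorphic to $C(X)\rtimes G$ for a free minimal action of a countable, torsion-free, acyclic, elementary amenable group on a finite-dimensional continuum. If $K_1(A)=0$, the continuum can be chosen one-dimensional.
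\end{theorem}

\begin{proof}
Take the system of lemma \ref{K0}. If $K_1(A)\neq0$, apply lemma \ref{K1} with $L=K_1(A)$. The resulting action is free and minimal, so its crossed product is classifiable by theorem \ref{KN}, and has trace simplex $\Delta$. Its $K$-groups, unit and pairing are those of $A$. By theorem \ref{class}, it is isomorphic to $A$.
\end{proof}

So the crossed products in theorem \ref{KN} are exactly the stably finite classifiable $C^\ast$-algebras. For example, every infinite-dimensional simple unital AF algebra is the crossed product of a free minimal action on a one-dimensional continuum.

We end with two consequences. The transformation groupoid of a free action is principal, so every stably finite classifiable algebra has an untwisted principal \'etale groupoid model. Also, if $V$ is a countable $G$-invariant subgroup of $C(X,\T)$ that separates points, then $V\rtimes G$ generates $C(X)\rtimes G$. Hence every such algebra is a quotient of the group $C^\ast$-algebra of a countable elementary amenable group.

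\end{document}
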